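# Kazhdan groups of homeomorphisms of closed manifolds

Claude

*Autonomous unpublished manuscript*

A countable group has Kazhdan's property (T) if all its isometric actions on Hilbert spaces have a fixed point. It is an old question whether an infinite group of this kind can act faithfully on the circle or on the line. The partial answers have been negative. Lattices of higher rank cannot, and neither can a Kazhdan group whose action is sufficiently differentiable.

These results rely on an ambient Lie group or on derivatives. Homeomorphisms allow an operation which is unavailable in both settings. Any countable set of them, supported in a ball, can be stored side by side in a single homeomorphism and recovered from it by commutators. With some care, everything stored in this way has bounded orbits in Hilbert space.

This does not yet give property (T). The storing element is a new generator, and the words which involve it have not been stored. It can, however, hold disjoint copies of itself. We shall see that a long random word needs nothing more. The resulting construction answers the question affirmatively, and it works on every closed manifold.

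Keywords: Property (T), left-orderable groups, groups of homeomorphisms.

AMS Classification: 22D55, 20F60, 57S05, 37E10, 20E32

### The result

Let $M$ be a closed connected topological manifold of dimension $n\ge 1$, and let $G$ be the group of its homeomorphisms which are isotopic to the identity. We prove the following.

*There are a finite set $Q\subset G$ and a number $\varepsilon>0$ such that, for every countable subgroup $\Lambda$ of $G$, some $F\in G$ gives a group $H=\langle Q,F\rangle$ with these properties.*

*Containment.* $H$ contains $\Lambda$.

*Rigidity.* $H$ has property (T). In a unitary representation of $H$ without nonzero invariant vectors, every unit vector is moved a distance at least $\varepsilon$ by some element of $Q\cup\{F\}$.

*Simplicity.* $H$ is an infinite simple group.

*Density.* $H$ is dense in $G$ for the compact-open topology.

In particular, an infinite simple Kazhdan group acts faithfully on the circle. Lifting to the line gives a second statement.

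*Every countable left-orderable group embeds in a left-orderable group with property (T).*

> Thus infinite Kazhdan groups act faithfully on $\mathbb R$. By *"Shift group"* they also act faithfully with compact support on every manifold of positive dimension. Every countable Kazhdan group is a quotient of a finitely presented one [S2], so some finitely presented Kazhdan group acts on $\mathbb R$ without a fixed point.

The questions on the line and the circle are discussed in [BHV, DNR, N3]. For lattices of higher rank, the obstructions are due to Witte, Ghys, Burger-Monod and Deroin-Hurtado [W, Gh, BM, DH]. Navas proved that Kazhdan groups of $C^{1+\alpha}$ diffeomorphisms of the circle are finite if $\alpha>1/2$ [N1]. Lodha-Matte Bon-Triestino obtained finiteness for piecewise smooth actions [LMT].

Several weaker positive results were known. The group $\mathbb F_2\ltimes\mathbb Z^2$ is left-orderable and has property (T) relative to $\mathbb Z^2$, see [N2]. The uncountable group of all homeomorphisms of a sphere has bounded orbits in every isometric action, by Calegari-Freedman and Cornulier [CF]. Duchesne found a closed group of circle homeomorphisms, not locally compact, which has property (T) as a topological group [D]. The closest predecessor of our first statement is the theorem of Le Roux-Mann that every countable subgroup of $G$ lies in a finitely generated one [LM]. We know of no earlier example of an infinite countable Kazhdan group acting faithfully in dimension one.

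The proof rests on three points.

- Storage along a *shift with relative property (T)* bounds the displacement of all stored elements by one constant.
- The fixed spaces of the groups supported in the balls of a cover are preserved by each other's *projections*. This turns local bounds into a global one, whatever the topology of $M$.
- The storing element is *self-similar*. A product of many disjoint conjugates of it then costs no more than a single one.

Indented paragraphs contain routine verifications and side remarks. The raised numbers point to the appendix, where the borrowed techniques are credited.

### Idea of proof

Let $H$ act by isometries on a Hilbert space, and let $\xi$ be a point which the generators move by at most $\delta$. In an action without fixed point, there is always a choice of $\xi$ which a random word of length $N$ moves by roughly $\sqrt N\,\delta$ or more. We construct $H$ so that, for one large $N$, random words move every $\xi$ much less than that.

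The set $Q$ will contain an element $T$ whose powers move $\xi$ by at most a constant times $\delta$. The images of a small open set under these powers serve as storage places. We fill them with the local elements of a large countable group $L$ containing $Q$ and $\Lambda$, and make this part of a new generator $F$. All of $L$ then moves $\xi$ by at most $C\delta$. The constant $C$ does not depend on $L$, nor on how far out the storage begins. We may therefore confine $F$ to as small a ball $B$ as we like, around a point $z$ fixed in advance.

A word in $Q$ and $F$ is a product of conjugates $gF^{\pm1}g^{-1}$ and one element of $L$. If $B$ is small, two of these conjugates have disjoint supports unless the points $gz$ coincide. For a random word these points seldom repeat. The conjugates can thus be sorted into a few *layers*, each made of disjoint copies of $F$ or of $F^{-1}$.

It remains to bound a layer independently of its size. For this we let $F$ contain a sequence of copies of itself, shifted by an element $R$. The commutator $[F,R^k]$ consists of the first $k$ copies, and one conjugation carries them to the positions required by the layer. Both $R$ and the conjugating map can be chosen before the content of $F$ is known. We include them in $L$, which closes the construction.

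## CONSTRUCTIONS

### Concepts

A *ball* in $M$ is the image $U$ of the open unit ball under a given chart $\mathbb R^n\to M$. The *support* of a homeomorphism is the closure of the set of points it moves. The homeomorphisms with support in $U$ form a group $G_U$, which lies in $G$ by the Alexander trick. The closure of a ball can be mapped into any nonempty open set by an element of $G$. We write $[x,y]=xyx^{-1}y^{-1}$.

We use *fragmentation* in two forms. Given an open cover of $M$, every element of $G$ is a product of elements of $G$ each supported in a member of the cover [EK, Cor. 1.3]. Given a cover of a ball $U$ by open subsets of $U$, every element of $G_U$ is a product of elements of $G_U$ each supported in a member.

> For the second form, let $g\in G_U$. Take a smooth vector field with compact support in $U$ whose time one map $\varphi$ carries the support of $g$ into one member. A partition of unity fragments the short time maps of the field, hence $\varphi$. Now $g=\varphi^{-1}(\varphi g\varphi^{-1})\varphi$.

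Let $f_i$ be countably many homeomorphisms supported in pairwise disjoint open sets $W_i$ whose diameters tend to zero. Their *disjoint product* $\prod f_i$ equals $f_i$ on $W_i$ and the identity elsewhere. It is a homeomorphism, since it and its inverse are uniform limits of the finite products. A sequence of sets *converges* to a point if each neighborhood of the point contains almost all of them.

Fix a cover of $M$ by balls $U_1,\dots,U_r$. For each $a$ and each point $p\in U_a$ with rational coordinates, fix *contractions* $\psi_{a,p,m}\in G_{U_a}$, $m\ge1$. They are to move each point along the segment joining it to $p$, and to converge to $p$ uniformly on compact subsets of $U_a$ as $m\to\infty$.

> One may take the time $m$ map of the field $\chi_m(x)(p-x)$, where $\chi_m\ge0$ is smooth, has compact support in the unit ball, and equals $1$ for $|x|\le 1-1/m$.

For a subgroup $L$ of $G$ put $L_a=L\cap G_{U_a}$. We call $L$ *full* if it is countable and satisfies:

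(1) $L$ is dense in $G$ and contains all $\psi_{a,p,m}$.

(2) $L$ is generated by $L_1,\dots,L_r$.

(3) For all $a$ and $b$, the group $L_b$ is generated by its elements of the following two kinds: those with support disjoint from $U_a$, and those supported in a set $V\subset U_b$ which meets $U_a$ and is a round open ball in the chart of $U_a$.

Every countable subset of $G$ lies in a full subgroup.

> Add the contractions and a countable dense subset of $G$, and take the group generated. For each of its elements, add the factors of one fragmentation over $U_1,\dots,U_r$. The set $U_b\setminus\overline{U_a}$ and the round balls in (3) cover $U_b$. For each element supported in $U_b$ and each $a$, add the factors of one fragmentation over this cover. Repeat countably often and take the union.

Suppose a group acts by affine isometries on a real Hilbert space with a chosen point $\xi$. The *displacement* of $g$ is $\|g\|=|g\xi-\xi|$. It satisfies $\|g^{-1}\|=\|g\|$ and $\|gh\|\le\|g\|+\|h\|$.

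### Frame

Let $\mathbb F_2$ be the free subgroup of finite index in $SL_2(\mathbb Z)$ generated by $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. The *shift group*$^{\langle1\rangle}$ is $\Gamma=\mathbb F_2\ltimes\mathbb Z^2$. Let $\Sigma$ consist of these two matrices and the two basis vectors of $\mathbb Z^2$, and let $T$ be the first basis vector. Fix a ball $O$ in $M$. The following is shown in *"Shift group"*.

(a) There is a constant $\kappa\ge1$ such that, for all isometric actions of $\Gamma$ on Hilbert spaces, all points $\xi$ and all $i\in\mathbb Z$,
$$\|T^i\|\le\kappa\,\max_{s\in\Sigma}\|s\|.$$

(b) There are an embedding $\Gamma\subset G_O$ and a nonempty open set $D\subset O$ such that the sets $T^iD$, $i\ge0$, are pairwise disjoint and converge to a point $z\in O$.

Choose $S\in G$ supported in $D$, and a ball $E\subset D$, such that the sets $S^jE$, $j\ge0$, are pairwise disjoint and converge to a point of $D$. A homothety cut off outside a small ball will do. Choose $e_1,\dots,e_r\in G$ with $e_a(\overline{U_a})\subset E$. The *frame* is the family
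$$Q=\Sigma\cup\{S,e_1,\dots,e_r\}.$$
We set
$$C=2r(6+4\kappa).$$

### Scale

The *alphabet* consists of the $d=2r+13$ formal letters $q^{\pm1}$ for $q\in Q$, $F^{\pm1}$ and $1$. For the moment $F$ is only a symbol. For a letter $s$, let $\bar s\in G$ be its value, with $F^{\pm1}$ replaced by $1$.

Let $s_1,s_2,\dots$ be independent letters, uniformly distributed in the alphabet. Put $g_0=1$ and $g_j=\bar s_1\cdots\bar s_j$. The *multiplicity* of the word $s_1\cdots s_N$ is
$$\nu=\max_{y\in M}\ \#\{\,0\le j<N:\ g_jz=y\,\}.$$
It depends on the frame only. In *"Returns"* we show that $\mathbb E\,\nu^2=O(N^{2/3})$. Fix $N\ge1$ with
$$2000\,d\,C^2\cdot\mathbb E\,\nu^2\le N.$$

Let $Q_N$ be the finite set of products of at most $N$ elements of $Q\cup Q^{-1}$. Choose a chart centered at $z$, with closed balls $B$ and $2B\subset O$ of radii $1$ and $2$, so small that
$$g(2B)\cap g'(2B)=\emptyset\qquad\text{for all } g,g'\in Q_N \text{ with } gz\ne g'z.$$

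### Layers

We work in this chart. Take points $p,p'$ with $|p|=1/2$ and $|p'-p|=1/10$. Let $B_0$ be the open ball of radius $1/8$ about $z$, and $B_1$ the open ball of radius $1/4$ about $p$. They are disjoint and lie in $B$. Choose $R\in G$ supported in $B_1$, and $c\in G$, such that
$$R(x)=p+\tfrac12(x-p)\quad\text{for }|x-p|\le\tfrac18,\qquad\qquad c(x)=p'+\tfrac1{100}\,x\quad\text{for }x\in 2B.$$
Put $c_j=R^jc$ for $j\ge0$. On $2B$, the map $c_j$ is a similarity of ratio $2^{-j}/100$. The points of $c_j(2B)$ have distance between $0.08\cdot2^{-j}$ and $0.12\cdot2^{-j}$ from $p$. So the sets $c_j(2B)$ are pairwise disjoint and lie in $B_1$.

A *layer* is a nonempty subset $Y$ of $Q_N$ on which $g\mapsto gz$ is injective. The following is shown in *"Germs"*.

(c) Each layer has a numbering $Y=\{h_0,\dots,h_{k-1}\}$ and an element $u_Y\in G$ such that $u_Yc_j=h_j$ on $B$ for all $j<k$.

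Fix such an element $u_Y$ for each of the finitely many layers.

### Carrier

Let $\Lambda$ be a countable subgroup of $G$. Choose a full subgroup $L$ which contains $\Lambda$, $Q$, $R$ and all $u_Y$.

Take $i_0$ with $T^iD\subset B_0$ for $i\ge i_0$. List all pairs $(f,a)$ with $f\in L_a$ as $(f_i,a_i)$, $i\ge i_0$. Form the disjoint products$^{\langle2\rangle}$
$$\hat f_i=\prod_{j\ge0}S^j\,(e_{a_i}f_ie_{a_i}^{-1})\,S^{-j},\qquad\qquad F_0=\prod_{i\ge i_0}T^i\hat f_i\,T^{-i}.$$
The first is supported in $D$, the second in $B_0$.

For a finite sequence $\alpha=(j_1,\dots,j_l)$ of nonnegative integers, possibly empty, put $c_\alpha=c_{j_1}\cdots c_{j_l}$. The *carrier* is the disjoint product
$$F=\prod_\alpha c_\alpha F_0\,c_\alpha^{-1}.$$

> The sets $B_0,c_0(B),c_1(B),\dots$ are pairwise disjoint subsets of $B$. Hence the balls $c_\alpha(B_0)$ are pairwise disjoint. Only finitely many $c_\alpha$ have ratio above a given positive number, so the diameters tend to zero.

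The carrier is supported in $B$, hence belongs to $G_O$. It agrees with $F_0$ on $B_0$ and satisfies
$$F=F_0\cdot\prod_{j\ge0}c_jFc_j^{-1}.$$
We set $H=\langle Q,F\rangle$ and $\varepsilon=1/(2N)$.

### Comments

The order of the choices matters. The frame determines $C$, $d$ and the law of $\nu$. These determine $N$, which determines $B$, $R$ and the $u_Y$. Only then do we choose $L$, and $F$ comes last. Nothing stored in $F_0$ depends on $F$. In particular, $Q$ and $\varepsilon$ are independent of $\Lambda$.

The index $i_0$ may be enormous compared with $N$, so the stored elements may have enormous word length. Property (a) makes this harmless, because it bounds the displacement of $T^i$ for all $i$.

The carrier contains arbitrarily small copies of arbitrary homeomorphisms. The action is therefore far from differentiable, in agreement with [N1].

## PROOFS

### Logical structure

The sections *"Shift group"*, *"Returns"* and *"Germs"* justify the choices made above and do not involve the carrier. In *"Extraction"* we prove two commutator identities. The first shows that $H$ contains $L$ and bounds the displacements of the groups $L_a$. In *"Projections"* this bound is extended to $L$. Together with the second identity it gives the estimate of *"Long words"*, from which *"Fixed points"* derives property (T). The last two sections treat simplicity and left orders.

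### Shift group

We prove (a). The pair $(SL_2(\mathbb Z)\ltimes\mathbb Z^2,\mathbb Z^2)$ has relative property (T) [BHV, Thm. 4.2.2]. Hence $\mathbb Z^2$ has bounded orbits in every isometric action of $SL_2(\mathbb Z)\ltimes\mathbb Z^2$ on a Hilbert space [J]. The same holds for actions of $\Gamma$. Indeed, such an action induces one of the larger group on a finite product of copies of the space. The normal subgroup $\mathbb Z^2$ acts factor by factor, and on the first factor as given.

Suppose that no constant $\kappa$ works. After rescaling, we find for each $m\ge1$ an action, a point and an integer $i_m$ with
$$\max_{s\in\Sigma}\|s\|\le2^{-m},\qquad \|T^{i_m}\|\ge m.$$
Take the chosen points as origins. By the first inequality, $\Gamma$ acts isometrically on the Hilbert sum of these spaces. By the second, $T$ has an unbounded orbit there. This is a contradiction.

We prove (b). A countable group is left-orderable if and only if it acts faithfully on $[0,1]$, or equivalently on $\mathbb R$, by increasing homeomorphisms. Free groups and $\mathbb Z^2$ are left-orderable, and so are extensions of left-orderable groups [DNR]. Thus $\Gamma$ acts faithfully on $[0,1]$.

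Any such action extends to one on $\mathbb R^n$ with compact support. Extend each homeomorphism $h$ of $[0,1]$ by the identity to $\mathbb R$. Put $h_\rho(x)=\rho\,h(x/\rho)$ for $0<\rho\le1$, and $h_0=\mathrm{id}$. For $(t,y)\in\mathbb R\times\mathbb R^{n-1}$ set
$$t_-=t-|y|,\qquad t_+=t+|y|,\qquad \rho=\max\bigl(0,\min(1,\,1+t_-,\,2-t_+)\bigr).$$
Let $h$ replace $(t_-,t_+)$ by $(h_\rho t_-,h_\rho t_+)$ and keep the direction of $y$.

> Each $h_\rho$ is increasing and is the identity outside $(0,1)$. So the rule preserves $\rho$ and the conditions $t_-<t_+$ and $t_-=t_+$. As $(hh')_\rho=h_\rho h'_\rho$, it defines an action. It is continuous, also at $\rho=0$ because $|h_\rho x-x|\le\rho$. It is trivial outside the compact set $-1\le t_-\le t_+\le2$.

For an open interval $J\subset[0,1]$ let $D(J)$ be the open set where $t_-,t_+\in J$. There $\rho=1$, so $h$ maps $D(J)$ onto $D(hJ)$. Choose $x\in(0,1)$ with $Tx\ne x$, and let $J$ be the open interval between $x$ and $Tx$. The intervals $T^iJ$, $i\ge0$, are pairwise disjoint and converge to a point. The same then holds for the sets $T^iD(J)$. Identifying $O$ with $\mathbb R^n$ gives (b).

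### Returns

We show that $\mathbb E\,\nu^2=O(N^{2/3})$.

No finitely additive probability measure defined on all subsets of $M$ is invariant under $Q$. Such a measure would vanish on $E$, which has infinitely many disjoint translates. It would then vanish on each $U_a$, hence on $M$.

Let $P$ be the average of the operators $\bar s$, over all letters $s$, on the space $\ell^2$ of the orbit $\langle Q\rangle z$. Its norm $\lambda$ is less than $1$.$^{\langle3\rangle}$

> The operator $P$ is self-adjoint, and $P\ge-1+2/d$ because $1$ is a letter. If its norm were $1$, there would be unit vectors $\varphi_m$ with $\langle P\varphi_m,\varphi_m\rangle\to1$. Then $|q\varphi_m-\varphi_m|\to0$ for all $q\in Q$. A weak-$*$ cluster point of the probability measures $|\varphi_m|^2$ would be an invariant finitely additive probability measure.

The probability that $g_tz=z$ is therefore at most $\lambda^t$. For $j\le l\le m$, the event $g_jz=g_lz=g_mz$ says that $\bar s_{j+1}\cdots\bar s_l$ and $\bar s_{l+1}\cdots\bar s_m$ both fix $z$. These products are independent, so the event has probability at most $\lambda^{l-j}\lambda^{m-l}$. The number of triples $0\le j\le l\le m<N$ for which it occurs is at least $\nu^3/6$. Hence
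$$\mathbb E\,\nu^3\le\frac{6N}{(1-\lambda)^2}.$$
The assertion follows from $\mathbb E\,\nu^2\le(\mathbb E\,\nu^3)^{2/3}$.

### Germs

Let $x_0,\dots,x_{k-1}$ be distinct points, and let $v_0,\dots,v_{k-1}\in G$ be such that the points $v_jx_j$ are distinct. If $n=1$, assume that both families have the same cyclic order. We show that some $u\in G$ agrees with $v_j$ near $x_j$ for all $j$.

For $n=1$ this is monotone interpolation. Let $n\ge2$. The complement of a finite set in $M$ is connected, so its compactly supported isotopies act transitively on tuples of distinct points. After composing all $v_j$ with one element of $G$, we may assume that $v_jx_j=x_j$. It then suffices to prove the following claim, apply it to each $v_j$, and multiply.

*If $v\in G$ fixes $x$, and $Z$ is a finite set not containing $x$, then some element of $G$ equals $v$ near $x$ and the identity near $Z$.*

Write $v=b_l\cdots b_1$ with each $b_i$ supported in a ball $V_i$. Let $X$ be the set of the points $b_i\cdots b_1x$, $0\le i\le l$. We may assume that $Z$ misses $X$. Otherwise, move $Z$ off $X$ by an element which is the identity near $x$, and conjugate back at the end.

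Choose $\varphi_i\in G$, equal to the identity near $X$, which moves $Z$ out of $\overline{V_i}$. Then $\varphi_i^{-1}b_i\varphi_i$ is the identity near $Z$ and agrees with $b_i$ near $b_{i-1}\cdots b_1x$. The product of these elements proves the claim.

We deduce (c). Number the layer as $Y=\{h_0,\dots,h_{k-1}\}$. If $n=1$, do so in such a way that the points $h_jz$ have the cyclic order of the points $c_jz$. Apply the above to $x_j=c_jz$ and $v_j=h_jc_j^{-1}$. We get $u\in G$ and a neighborhood $B'\subset B$ of $z$ with $uc_j=h_j$ on $B'$ for all $j<k$.

Choose $\sigma\in G$ supported in $2B$ with $\sigma(B)\subset B'$, and put
$$u_Y=\Bigl(\prod_{j<k}h_j\sigma^{-1}h_j^{-1}\Bigr)\;u\;\Bigl(\prod_{j<k}c_j\sigma c_j^{-1}\Bigr).$$
In each bracket the factors have disjoint supports. For $x\in B$, the three maps, read from the right, send $c_jx$ successively to $c_j\sigma x$, $h_j\sigma x$ and $h_jx$. This proves (c).

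### Extraction

We show that, for all $i\ge i_0$ and all layers $Y$ with $k$ elements,
$$f_i=e_{a_i}^{-1}\,[\,T^{-i}FT^i,\,S\,]\;e_{a_i},\tag{I}$$
$$\prod_{g\in Y}gFg^{-1}=u_Y\,[F,R^k]\;u_Y^{-1}.\tag{II}$$

On $T^iD$ the carrier agrees with $T^i\hat f_iT^{-i}$. So $T^{-i}FT^i=\hat f_i\,h$, where $h$ is the identity on $D$. The element $h$ commutes with $\hat f_i$ and $S$, which are supported in $D$. The commutator in (I) therefore equals $\hat f_i\cdot S\hat f_i^{-1}S^{-1}$. Conjugation by $S$ removes the factor with $j=0$ from the product defining $\hat f_i$. The commutator is thus equal to this factor, which is (I).

The element $R$ is the identity on $B_0$, and $R^kc_j=c_{j+k}$. Hence
$$R^kFR^{-k}=F_0\cdot\prod_{j\ge k}c_jFc_j^{-1},\qquad\text{so that}\qquad [F,R^k]=\prod_{j<k}c_jFc_j^{-1}.$$
As $F$ is supported in $B$, property (c) gives (II).

By (I), the group $H$ contains all $L_a$, hence $L$. This proves *containment* and *density*.

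From here to the end of *"Fixed points"*, let $H$ act by affine isometries on a real Hilbert space. For a point $\xi$ put
$$\delta=\delta(\xi)=\max_{s\in Q\cup\{F\}}|s\xi-\xi|.$$
From (I) and (a) we obtain
$$\|f\|\le(6+4\kappa)\,\delta\qquad\text{for all } f\in L_1\cup\dots\cup L_r.$$

### Projections

We show that $\|g\|\le C\delta$ for all $g\in L$.

The orbit $L_a\xi$ is bounded, hence so are all orbits of $L_a$. The circumcenter of $L_a\xi$ is fixed by $L_a$ and lies in the closed convex hull of this orbit. So the fixed points of $L_a$ form a nonempty closed affine subspace $A_a$, at distance at most $(6+4\kappa)\delta$ from $\xi$. The orthogonal projection $\pi_a$ onto $A_a$ is constant on each orbit of $L_a$, and therefore on the closed convex hull of each orbit.

We claim that $\pi_a(A_b)\subset A_b$ for all $a$ and $b$. Let $\eta\in A_b$. It suffices to show that $\pi_a\eta$ is fixed by each $h\in L_b$ of the two kinds in condition (3) on full subgroups.

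If the support of $h$ misses $U_a$, then $h$ commutes with $L_a$. It then preserves $A_a$ and commutes with $\pi_a$, so it fixes $\pi_a\eta$.

Otherwise $h$ is supported in a set $V\subset U_b$ which meets $U_a$ and is a round ball in the chart of $U_a$. Choose a rational point $p\in V\cap U_a$ and write $\psi_m=\psi_{a,p,m}\in L_a$. By convexity, $\psi_m(V)\subset V$. So $\psi_mh\psi_m^{-1}$ lies in $L_b$ for all $m$. For each $f\in L_a$, the element $\psi_mf\psi_m^{-1}$ is supported in $V$ when $m$ is large, and then lies in $L_b$ too.

Consequently, the point $\psi_m^{-1}\eta$ is fixed by $h$ for all $m$, and by any given $f\in L_a$ for large $m$. These points belong to the bounded orbit $L_a\eta$. Let $\zeta$ be the weak limit of a subsequence. The fixed set of an isometry is weakly closed, so $\zeta$ is fixed by $h$ and by $L_a$. As $\zeta$ lies in the closed convex hull of $L_a\eta$, we get $\zeta=\pi_a\zeta=\pi_a\eta$. The claim follows.

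By the claim, $\xi'=\pi_r\cdots\pi_1\xi$ belongs to all $A_a$. It is thus fixed by $L$. Projections do not increase distances, so
$$|\xi'-\xi|\le\sum_{a=1}^r|\pi_a\xi-\xi|\le r(6+4\kappa)\,\delta.$$
For $g\in L$ we conclude that $\|g\|\le2|\xi'-\xi|\le C\delta$.

### Long words

Let $w=s_1\cdots s_N$ be a word of multiplicity $\nu$, now evaluated in $H$. We show that
$$\|w\|\le11\,\nu\,C\delta.$$

Moving the letters of the frame to the right gives
$$w=\Bigl(\prod_{j:\ s_j=F^{\pm1}}g_{j-1}\,s_j\,g_{j-1}^{-1}\Bigr)\cdot g_N,$$
with the factors in increasing order of $j$. Call $g_{j-1}z$ the *site* of the factor with index $j$. This factor is supported in $g_{j-1}(B)$. By the choice of $B$, factors with different sites commute. At most $\nu$ factors share a site.

We may therefore reorder the product as follows. First come the earliest factors of all sites, then the second ones, and so on. This yields at most $\nu$ blocks, in each of which the sites are distinct. Split each block according to the exponent of $F$. Each nonempty part is the left side of (II) for some layer, or its inverse.

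As $u_Y$ and $R^k$ lie in $L$, each part has displacement at most $(4C+2)\delta\le5C\delta$. There are at most $2\nu$ parts, and $g_N$ lies in $L$. Hence $\|w\|\le(10\nu+1)C\delta$, which gives the assertion because $\nu\ge1$.

For a random word, the choice of $N$ now yields
$$\mathbb E\,|w\xi-\xi|^2\le121\,C^2\delta^2\cdot\mathbb E\,\nu^2\le\frac{N}{16\,d}\,\delta(\xi)^2.$$
This holds at every point $\xi$.

### Fixed points

We show that for each $\xi$ there is a point $\eta$ with$^{\langle4\rangle}$
$$\delta(\eta)\le\tfrac12\,\delta(\xi),\qquad|\eta-\xi|\le N\delta(\xi).$$

With sums over the alphabet, put
$$\mu\eta=\frac1d\sum_ss\eta,\qquad\qquad \mathrm{var}(\eta)=\frac1d\sum_s|s\eta-\mu\eta|^2.$$
As $1$ is a letter, we have $\delta(\eta)^2\le4d\cdot\mathrm{var}(\eta)$.

The random points $X_j=s_1\cdots s_j\,\mu^{N-j}\xi$, $0\le j\le N$, form a martingale, since the action is affine. Its increments are orthogonal, and
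$$\mathbb E\,|X_{j+1}-X_j|^2=\mathrm{var}(\mu^{N-j-1}\xi).$$
Its last term is $X_N=w\xi$, whose mean is $X_0$. Therefore
$$\sum_{l=0}^{N-1}\mathrm{var}(\mu^l\xi)=\mathbb E\,|X_N-X_0|^2\le\mathbb E\,|w\xi-\xi|^2\le\frac{N}{16\,d}\,\delta(\xi)^2.$$
So some $\eta=\mu^l\xi$ with $l<N$ satisfies $\mathrm{var}(\eta)\le\delta(\xi)^2/(16d)$, which gives $\delta(\eta)\le\delta(\xi)/2$. This point is an average of images of $\xi$ under words of length $l$. Hence $|\eta-\xi|\le N\delta(\xi)$.

Iteration produces a Cauchy sequence. Its limit is fixed by $H$ and has distance at most $2N\delta(\xi)$ from $\xi$.

Apply this to a unit vector $\xi$ in a unitary representation without nonzero invariant vectors. The only fixed point is $0$, so $\delta(\xi)\ge1/(2N)=\varepsilon$. This proves *rigidity*.

### Simplicity

Let $K$ be a normal subgroup of $H$ containing an element $h\ne1$. Choose a nonempty open set $W$ disjoint from $hW$. If $x,y\in H$ are supported in $W$, then $hx^{-1}h^{-1}$ commutes with both, so that$^{\langle5\rangle}$
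$$[x,y]=[\,[x,h],\,y\,]\in K.$$

The elements of $G$ which map $\overline O$ into $W$ form a nonempty open set. By *density*, one of them lies in $H$. Hence $K$ contains the commutator of any two elements of $H$ supported in $O$.

The elements $T$, $S$, $F$ and $R$ belong to $H$ and are supported in $O$. By (I), the group $K$ contains all $f_i$, hence $L$ and $Q$. By (II) for the layer $\{1\}$, it contains $F$. Thus $K=H$. As $H$ contains $\Gamma$, it is infinite. This proves *simplicity* and completes the proof of the first statement.

### Left orders

Let $\Lambda_0$ be a countable left-orderable group. It acts faithfully on $[0,1]$, hence on $M=\mathbb R/\mathbb Z$ with a fixed point at $0$. Let $\Lambda$ be generated by $\Lambda_0$ and the rotation by $1/2$. Let $H\supset\Lambda$ be the group constructed above, and let $\tilde H$ be the group of all lifts of its elements to $\mathbb R$.

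The group $\tilde H$ acts faithfully on $\mathbb R$ by increasing homeomorphisms, so it is left-orderable. The lifts of the elements of $\Lambda_0$ which fix $0$ form a copy of $\Lambda_0$ in it.

It is a central extension of $H$ by the group generated by the unit translation $\tau$. As $H$ is perfect, the abelianization of $\tilde H$ is generated by the class of $\tau$. If it were infinite, some homomorphism $\tilde H\to\mathbb Z$ would send $\tau$ to $1$. This is impossible, because $\tau$ is the square of the translation by $1/2$, which lies in $\tilde H$.

By a theorem of Serre, a countable central extension of a Kazhdan group has property (T) if its abelianization is finite [BHV, Thm. 1.7.11]. So $\tilde H$ has property (T), and the second statement is proved.

### Appendix

The following notes credit the sources of the techniques used above.

⟨1⟩ Shift group: The relative property (T) goes back to Kazhdan and Margulis. Its use to bound the displacement of large subsets follows Shalom [S1]. For $\mathbb F_2\ltimes\mathbb Z^2$ as a group acting on the interval, see [N2].

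⟨2⟩ Carrier: Writing a homeomorphism as a commutator by infinite repetition is Anderson's device [A]. Storage along two shifts, and with it identity (I), is the method of Calegari-Freedman [CF] and Le Roux-Mann [LM]. It is combined here with the shift group and with the self-similarity behind (II).

⟨3⟩ Returns: The bound on the norm of $P$ is Kesten's amenability criterion [K], in its form for actions.

⟨4⟩ Fixed points: That slow displacement of random walks forces a fixed point is an argument of Gromov [Gr], developed further by Naor-Silberman [NS]. It is a quantitative counterpart of the harmonic cocycles in [S2].

⟨5⟩ Simplicity: The double commutator argument is due to Higman and Epstein, see [E].
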